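\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}

\title{Self-attracting self-avoiding walk at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study self-avoiding walk on $\Z^d$, $d\ge2$, with a short-range self-interaction. For bounded step distributions, Hammond and Helmuth proved that the connective constant exists when the walk attracts itself weakly. We prove that it exists for attractions of any strength, and indeed for every local interaction. It is also the growth rate of bridges, polygons and uniform stars, and the convergence holds at a polynomial rate. For the nearest-neighbour contact model, this proves the conjecture that linear, ring and star polymers have the same free energy at all temperatures. We also obtain existence at all temperatures for the infinite-range step distributions considered by Ueltschi.

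\smallskip
\noindent\textbf{Keywords.} Self-attracting walk, interacting self-avoiding walk, connective constant, free energy, self-avoiding polygons, P\'osa rotations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model definition}

Fix $d\ge2$. Write $o$ for the origin of $\Z^d$ and $e_1,\dots,e_d$ for the unit vectors. A \emph{step distribution} is a probability distribution $D$ on $\Z^d\setminus\{o\}$ that is invariant under permutations and sign changes of the coordinates and has $D(e_1)>0$. Its support is denoted by $S$, and $D$ is \emph{bounded} if $S$ is finite. A \emph{bond} is a pair $\{x,y\}$ with $x-y\in S$. For a set $F$ of bonds, $V(F)$ is the set of their endpoints.

Fix an integer $r\ge1$ and let $B=[-r,r]^d\cap\Z^d$. A \emph{local interaction} is a real function $\varphi(U,E)$ of a subset $U\subset B$ and a set $E$ of pairs of points of $B$. We require that $\varphi$ be invariant under the symmetries of $B$ and that $\varphi(\emptyset,\emptyset)=0$. The energy and the weight of a finite set $F$ of bonds are
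\begin{gather*}
H(F)=-\sum_{x\in\Z^d}\varphi\bigl(V(F-x)\cap B,\ \{e\in F-x: e\subset B\}\bigr),\\
W(F)=e^{-H(F)}\prod_{\{x,y\}\in F}D(x-y).
\end{gather*}
The weight of a self-avoiding walk is the weight of its set of bonds.

\begin{example}\label{ex:models}
Both of the following models have this form, with $r=1$.
\begin{enumerate}
\item The \emph{$\kappa$-ASAW} of Hammond and Helmuth \cite{HH} gives a factor $1+\kappa$ to each pair of bonds that form opposite sides of a unit square. Take $\varphi$ to be $\frac14\log(1+\kappa)$ times the number of such pairs whose square contains $o$. Any $\kappa>-1$ is allowed.
\item The \emph{contact model}, or interacting self-avoiding walk, gives a factor $e^\beta$ to each \emph{contact}, that is, each pair of neighbouring visited sites that is not a bond of the walk. Take $\varphi$ to be $\beta/2$ times the number of contacts containing $o$.
\end{enumerate}
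\end{example}

Let $c_n$ be the total weight of the $n$-step self-avoiding walks from $o$, and let $c_n(x)$ be the contribution of those that end at $x$. Let $b_n$ be the contribution of the \emph{bridges}, whose first coordinates satisfy $0<(\omega_i)_1\le(\omega_n)_1$ for $1\le i\le n$. Let $p_n$ be the total weight of the \emph{polygons}, that is, the cycles with $n\ge3$ bonds, counted up to translation. Finally, for $1\le f\le 2d$, let $s_{f,n}$ be the total weight of the \emph{uniform $f$-stars}. These are the unions of $f$ self-avoiding walks of $n$ steps that start at $o$ and are otherwise disjoint.

\subsection{Lack of sub- and supermultiplicativity}

Cutting a self-attracting walk in two forfeits the reward between the halves, so $(c_n)$ need not be submultiplicative. Joining two walks is no easier. Under strong attraction a walk is expected to form a dense globule, and its endpoints may be buried deep inside. Polygons do not have this defect, because they can be joined at their extreme points.

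For ordinary self-avoiding walk, endpoints are freed by the unfolding of Hammersley and Welsh \cite{HW}. Unfolding can destroy a number of contacts proportional to the length of the walk. Hammond and Helmuth showed that entropy makes up for this loss when the attraction is weak. At low temperature a different operation is needed, one that changes the energy by $o(n)$.

\section{Results}

\subsection{Connective constants}

Theorem 2.1 of \cite{HH} states that $\lim c_n^{1/n}$ exists for $\kappa$-ASAW when $0<\kappa<\kappa_0(D)$. Our main result removes the restriction on $\kappa$ and identifies the limit.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and let $D$ be bounded. For every local interaction there is a $\mu\in(0,\infty)$ such that, for all $1\le f\le2d$ and $x\ne o$,
\[
\lim_{n\to\infty}c_n^{1/n}=\lim_{n\to\infty}b_n^{1/n}=\lim_{n\to\infty}p_{2n}^{1/(2n)}=\lim_{n\to\infty}s_{f,n}^{1/(fn)}=\limsup_{n\to\infty}c_n(x)^{1/n}=\mu .
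\]
In particular, the connective constant of $\kappa$-ASAW exists for every $\kappa>-1$.
\end{theorem}

Taking $D$ uniform on the neighbours of $o$ in Example~\ref{ex:models}(2) gives the following statement, which is conjecture (1.7) of \cite{BW}.

\begin{corollary}\label{cor:contact}
In the nearest-neighbour contact model on $\Z^d$, $d\ge2$, the limiting free energies per step of walks, polygons and uniform $f$-stars exist and are equal for every $\beta\in\mathbb R$.
\end{corollary}

Thus, if the free energy of one of these polymers is singular at some temperature, they all have the same singularity there.

\subsection{Rates of convergence}

Define
\begin{equation}\label{eq:theta}
\theta=\max\Bigl\{\frac12,\ \frac5{2d+2}\Bigr\},\qquad \delta=\frac1{10d(d+1)} .
\end{equation}
So $\theta=5/6$ for $d=2$, $\theta=5/8$ for $d=3$, and $\theta=1/2$ for $d\ge4$.

\begin{theorem}\label{thm:rate}
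In the setting of Theorem~\ref{thm:main}, there is a $C$ such that for all $n\ge1$
\[
e^{-Cn^{1-\delta}}\mu^n\le b_n\le c_n\le e^{Cn^{\theta}}\mu^n .
\]
\end{theorem}

For $d\ge4$ this extends the Hammersley--Welsh bound $c_n\le e^{C\sqrt n}\mu^n$ to all temperatures.

\subsection{Infinite-range step distributions}

Ueltschi \cite{U} studied weak attraction for step distributions that satisfy
\begin{equation}\label{eq:smooth}
\inf\bigl\{D(y)/D(x):\ x,y\neq o,\ \|x-y\|_1=1\bigr\}>0 .
\end{equation}
Here too the strength of the interaction is irrelevant to existence.

\begin{theorem}\label{thm:smooth}
Let $d\ge2$ and let $D$ satisfy \eqref{eq:smooth}. For every local interaction the limit $\mu=\lim c_n^{1/n}$ exists in $(0,\infty)$, and $c_n\le e^{Cn^\theta}\mu^n$ for some $C$ and all $n\ge1$.
\end{theorem}

\subsection{Main idea}

Take two $n$-step walks with the same endpoints, and translate one of them by a vector of length $O(n^\theta)$. By averaging, the vector can be chosen so that the walks come close to each other at only $O(n^{\theta-1/2})$ places. We erase the second walk at those places. What remains would be a polygon if we could join a few pairs of loose ends, and the two ends in each pair are not far apart.

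The heart of the proof is that two ends at distance $\rho$ can be joined at a cost $e^{O(\rho+\sqrt n)}$, however densely they are surrounded. There are three steps.
\begin{enumerate}
\item Within distance $O(\sqrt n)$ of the ends there is a hyperplane that meets only $O(\sqrt n)$ bonds. We pull the configuration apart along it. This opens a gap that is crossed only by parallel strands.
\item We drive both ends into the gap. An end repeatedly takes the longest possible step towards the gap. If it lands on an occupied site, it attaches there and releases one of the old bonds at that site. The released bond points backwards by less than the step just taken, so the new end is strictly nearer to the gap.
\item Inside the gap we reconnect the two ends and the strands that lie between them.
\end{enumerate}
The same procedure merges two cycles that touch. Cycles that do not touch have independent weights, so walks are bounded in terms of polygons.

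\subsection{Discussion}

For the contact model, Tesi, Janse van Rensburg, Orlandini and Whittington \cite{TJOW} proved, working in $d=3$, that the polygon free energy exists for all $\beta$ and equals that of walks for $\beta\le0$. Yu, Gaunt and Whittington \cite{YGW} treated stars for $\beta\le0$. Numerical evidence for equality at $\beta>0$ is given in these papers and in \cite{BW}. For attracting walks, existence of the limit was obtained at weak attraction by Ueltschi \cite{U}, and then by Hammond and Helmuth \cite{HH} for bounded step distributions. The survey \cite{CNPT} records the remaining range as open, and we know of no later progress on it.

Several ingredients below are borrowed. The move in step (2) is the rotation of P\'osa \cite{P}, known in polymer simulation as the backbite move \cite{M}. Forming a polygon from two walks with a common displacement, and joining polygons at extreme points, are classical devices from the theory of ordinary self-avoiding walk; see \cite{H} and \cite[Section 3.2]{MS}. We do not use the energy--entropy method of \cite{HH}.

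Some natural questions are not answered here. Infinite-range distributions that violate \eqref{eq:smooth} are not covered. The exponents in \eqref{eq:theta} are presumably not optimal: in a collapsed phase one expects $n\log\mu-\log c_n$ to be of the surface order $n^{1-1/d}$. For $d=2,3$ and small $\kappa$, the upper bound $e^{C\sqrt n}\mu^n$ of \cite{HH} is better than ours, and still better bounds are known without interaction \cite{Hu,Lu}. Finally, we do not prove that a collapse transition occurs, and we do not extend the mean-field theorem of \cite{HH}.

\section{Initial definitions, path transformations}\label{sec:transf}

\subsection{Conventions}

Distances are measured in the supremum norm $|\cdot|$ unless stated otherwise. Constants, including those implicit in $O(\cdot)$, depend only on $d$, $D$ and $\varphi$, and $C$ may change from line to line. The weight of a family is the sum of the weights of its members. To \emph{toggle} a bond is to add it if it is absent and to delete it if it is present. We use only three properties of the weight.
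\begin{enumerate}
\item[(W1)] Toggling a bond changes $H$ by $O(1)$. If $D$ is bounded, it also changes $\log W$ by $O(1)$.
\item[(W2)] If $V(F)$ and $V(F')$ are more than $2r$ apart, then $H(F\cup F')=H(F)+H(F')$ and $W(F\cup F')=W(F)W(F')$.
\item[(W3)] $H$ and $W$ are invariant under the symmetries of $\Z^d$, including translations.
\end{enumerate}

Until Section~\ref{sec:smooth}, $D$ is bounded and $R=\max_{b\in S}|b|$. A \emph{configuration} is a finite set of bonds in which all degrees are at most two. Its components are paths and cycles, and its \emph{ends} are its vertices of degree one. The next definition records which ends are to be joined.

\begin{definition}
A \emph{link} is a formal edge between two arbitrary vertices. Its \emph{length} is their distance. A \emph{linked configuration} is a configuration $F$ together with a finite list of links, such that every vertex has degree $0$ or $2$ when bonds and links are both counted.
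\end{definition}

Links carry no weight, and the words path and cycle always refer to $F$ alone. A link whose two endpoints coincide meets nothing else, and we discard such a link whenever one appears.

\subsection{Layers}

Let $a$ be the lexicographically largest element of $S$, so that $a_1=R$. Define
\[
\ell(x)=\begin{cases}x_1&\text{if }S=\{\pm e_1,\dots,\pm e_d\},\\ \sum_{i=1}^d(2R+1)^{d-i}x_i&\text{otherwise,}\end{cases}
\qquad h=\ell(a).
\]
Then $\ell(e_1)\ge\dots\ge\ell(e_d)\ge0$, and
\begin{equation}\label{eq:steep}
-h\le\ell(b)\le h-1\quad(b\in S\setminus\{a\}),\qquad h\ge\ell(e_1)+\ell(e_2).
\end{equation}
The first assertion holds because the entries of $a-b$ have modulus at most $2R$ and the first nonzero entry is positive. The second is clear in the nearest-neighbour case. In every other case, symmetry gives a $b\in S$ with nonnegative entries and with either $b_1\ge2$ or $b_1,b_2\ge1$.

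Given $t\in\Z$, define the \emph{layers}
\[
\Lambda_j=\{x: t+jh<\ell(x)\le t+(j+1)h\}=\Lambda_0+ja .
\]
The \emph{gap} at $t$ is $\Lambda_1\cup\dots\cup\Lambda_6$. The \emph{slab} at $t$ is $I_t=\{x:|\ell(x)-t|\le A\}$, where $A=h+r\sum_i\ell(e_i)$.

\begin{lemma}\label{lem:layer}
Any $x,y\in\Lambda_0$ are joined within $\Lambda_0$ by a self-avoiding nearest-neighbour path of length $O(|x-y|)$.
\end{lemma}

\begin{proof}
Let $v\in\Lambda_0$ and $i\ge2$. If $v+e_i\notin\Lambda_0$, then \eqref{eq:steep} shows that $v-e_1$ and $v-e_1+e_i$ lie in $\Lambda_0$. Likewise, if $v-e_i\notin\Lambda_0$, then $v+e_1$ and $v+e_1-e_i$ lie in $\Lambda_0$. So coordinates $2,\dots,d$ can be adjusted at a cost of at most two steps per unit. Each line parallel to $e_1$ meets $\Lambda_0$ in an interval of bounded length, so the first coordinate can be adjusted last. Finally, erase loops.
\end{proof}

\subsection{Stretches}

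The \emph{stretch at $t$} of a configuration $F$ is obtained as follows. Keep each bond that has an endpoint in $\{\ell\le t\}$, and translate all other bonds by $7a$. For each $v\in\Lambda_0$ that was incident to one bond of each kind, add the path $v,v+a,\dots,v+7a$. If there are links, translate their endpoints in $\{\ell>t\}$ by $7a$.

A configuration is \emph{open at $t$} if every bond that meets the gap has the form $\{v,v+a\}$.

\begin{lemma}\label{lem:stretch}
Let $F$ be a configuration with $j$ vertices in $I_t$. Its stretch at $t$ is a configuration that is open at $t$ and has the same number of cycles. The stretch changes $|F|$ and $\log W(F)$ by $O(j)$, and together with $t$ it determines $F$. A linked configuration with no link endpoint in $I_t$ is taken to a linked configuration with no link endpoint in the gap.
\end{lemma}

\begin{proof}
By \eqref{eq:steep}, the kept bonds lie in $\{\ell\le t+h\}$ and the translated bonds lie in $\{\ell>t+7h\}$. The added paths are disjoint, because their starting points are distinct elements of one layer, and their interiors lie in the gap. So the effect on the graph $F$ is to replace some vertices of degree two by paths. This proves the assertions about degrees, cycles and links. To invert the stretch, delete the bonds that meet the gap and translate the upper part back.

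To compare weights, first delete the $O(j)$ bonds that meet $I_t$. The parts above and below $I_t$ are then more than $2r$ apart, and they remain so when the upper part is translated. By (W2) and (W3) the translation does not change the weight. Adding $O(j)$ bonds completes the stretch, and (W1) applies.
\end{proof}

\subsection{Rotations}

Consider a linked configuration with a distinguished \emph{active} link $\{x,y\}$, and put $v=x+a$. The \emph{rotation at $x$} is defined by cases.
\begin{enumerate}
\item[(a)] If $\{x,v\}\in F$, delete this bond and move the active endpoint from $x$ to $v$.
\item[(b)] If $\{x,v\}\notin F$ and $v=y$, add $\{x,v\}$ and discard the active link.
\item[(c)] Suppose that $\{x,v\}\notin F$ and $v\ne y$. If two links meet at $v$, first replace them by a single link between their other endpoints. If $v\notin V(F)$, add $\{x,v\}$ and move the active endpoint to $v$. If $v\in V(F)$, choose a bond $\{v,u\}\in F$, taking it to be the first bond of the path in $F$ from $v$ to $x$ if there is such a path. Delete $\{v,u\}$, add $\{x,v\}$, and move the active endpoint to $u$.
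\end{enumerate}

\begin{lemma}\label{lem:rotation}
A rotation produces a linked configuration. It toggles only bonds at $x+a$, and the only bond it can add is $\{x,x+a\}$. It does not move any other link endpoint, and it does not increase the number or the total length of the other links. Moreover, one of the following holds.
\begin{enumerate}
\item The active link disappears, and at most one cycle is created.
\item No cycle is created, and the active endpoint moves to a vertex $x'$ with $|x'-x|\le2R$ and $1\le\ell(x')-\ell(x)\le2h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The degrees are checked directly in each case. A new cycle must contain $\{x,v\}$. In case (c) there is none, because after the deletion no path joins $v$ to $x$. If $x'=v$, then $\ell$ increases by $h$. Otherwise $x'=u=x+a-b$ with $b=v-u\in S$. Here $u\ne x$, since $\{x,v\}\notin F$. So $b\ne a$, and \eqref{eq:steep} gives the bounds.
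\end{proof}

\subsection{Splices}

\begin{lemma}\label{lem:splice}
Consider a linked configuration that is open at $t$. Suppose that the only link endpoints in the gap are the two endpoints of one link $\{x,y\}$. Then this link can be eliminated, with at most one cycle created, by toggling bonds within a nearest-neighbour connected set that contains $x$ and has $O(|x-y|)$ vertices, and its translates by $\pm a,\dots,\pm5a$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:layer} there is a self-avoiding nearest-neighbour path $\gamma_0,\dots,\gamma_m$ in $\Lambda_0$, with $m=O(|x-y|)$, such that $x\in\gamma_0+\Z a$ and $y\in\gamma_m+\Z a$. The vertices $\gamma_i+ja$ are distinct. They form a rectangular grid with columns $0\le i\le m$ and rows $1\le j\le6$, all of whose edges are bonds. We toggle only edges of this grid.

Discard the link, and delete all vertical edges of the grid from $F$. Since $F$ is open at $t$, rows $2$ to $5$ are now vacant. Each vertex of rows $1$ and $6$ is either vacant or has exactly one bond, which leaves the grid. Call the latter vertices \emph{terminals}. They are the only vertices of odd degree, counting links, so their number is even.

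Scan the terminals of row $1$ from left to right, keeping at most two of them \emph{pending}. On reaching a terminal $q$, proceed as follows.
\begin{itemize}
\item If none is pending, $q$ becomes pending.
\item Suppose that only $p$ is pending. If $p$ and $q$ are the two ends of one path in the current configuration, $q$ also becomes pending. Otherwise join $p$ to $q$ by an arc that runs along row $2$, after which none is pending.
\item Suppose that $p$ and $p'$ are pending, with $p$ on the left. They are the ends of one path, and $p'$ is the terminal immediately before $q$. Join $p'$ to $q$ along row $1$, after which only $p$ is pending.
\end{itemize}
These arcs are disjoint. Each joins two different paths, so no cycle is created. At the end of the scan at most two terminals are pending, and they lie to the right of all arcs in row $2$. They can therefore be extended vertically to row $3$. Treat row $6$ in the same way, using rows $5$ and $4$.

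By parity, the numbers of ends left in rows $3$ and $4$ are $(0,0)$, $(2,0)$, $(0,2)$, $(1,1)$ or $(2,2)$. In the cases $(2,0)$ and $(0,2)$, join the two ends along their row. In the case $(1,1)$, extend both ends to column $0$ and join them there. In the case $(2,2)$, extend the two left ends to column $0$ and the two right ends to column $m$, and join them in those columns. In this last case the two ends in each row belong to one path, so only the second join closes a cycle. In every case at most one cycle is created.
\end{proof}

\section{Existence of the connective constant: proof of Theorem~\ref{thm:main}}\label{sec:exist}

\subsection{Polygons and bridges}

We first define $\mu$ in terms of polygons and prove the lower bounds. A \emph{right cap} of a cycle is a bond $\{y,y+e_2\}$ of the cycle such that $y_1$ is the largest first coordinate on the cycle. A \emph{left cap} is defined using the smallest first coordinate.

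\begin{lemma}\label{lem:cap}
By toggling $O(1)$ bonds near a cycle, one can turn it into a longer cycle that has a left cap and a right cap in different hyperplanes.
\end{lemma}

\begin{proof}
Let $u$ be the lexicographically largest vertex of the cycle, and let $u'$ be a neighbour of $u$ on the cycle with $u-u'\neq a$. The half-lines $\{u+ja\}_{j\ge1}$ and $\{u'+ja\}_{j\ge1}$ are disjoint, and their points are lexicographically larger than $u$. Delete $\{u,u'\}$, and extend each end along its half-line until its first coordinate exceeds $u_1$.

The two new ends are the only occupied vertices in the box
\[
\{x: u_1<x_1\le u_1+R+1,\ |x_i-u_i|\le3R\text{ for }i\ge2\}.
\]
The nearest-neighbour graph on this box is $2$-connected. By Menger's theorem, disjoint paths in the box join the two ends to two vertices $y,y+e_2$ on the far face. Add these paths and the bond $\{y,y+e_2\}$. Then repeat the construction at the lexicographically smallest vertex, with all directions reversed.
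\end{proof}

For a large constant $C_0\ge1$, fixed in the next proof, set
\begin{equation}\label{eq:mu}
q_m=\Bigl(\frac{p_m}{C_0m^{C_0}}\Bigr)^{1/m},\qquad \mu_N=\max_{3\le m\le N}q_m,\qquad \mu=\sup_{m\ge3}q_m .
\end{equation}
By (W1), the numbers $q_m$ are bounded above independently of $C_0$. Since $p_4>0$, we have $0<\mu_4\le\mu<\infty$.

\begin{lemma}\label{lem:tube}
Let $m\ge3$, and let $n\ge4$ be even. The cycles with $n$ bonds that contain $\{o,e_2\}$ and lie in the tube $\{x: x_1\ge0,\ |x_i|\le Cm\text{ for }i\ge2\}$ have total weight at least $e^{-Cm}q_m^n$.
\end{lemma}

\begin{proof}
Assume that $p_m>0$. Apply Lemma~\ref{lem:cap} to each polygon of length $m$, and translate the result so that its left cap is $\{o,e_2\}$. This map is at most $Cm^C$-to-one. By the pigeonhole principle there is a family $\cF$ of capped cycles with $W(\cF)\ge p_m/(Cm^C)$, whose members have a common right cap and a common length $m'\in[m,m+C]$.

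Choose $2j$ members of $\cF$ and reflect every second one in the first coordinate. Translate them along $e_1$ so that they occupy consecutive slabs at distance $2r+1$ from one another. Facing caps are then aligned. Replace each pair of facing caps by two straight segments of length $2r+1$. This produces a cycle in the tube with $2j(m'+4r)-4r$ bonds, and distinct choices produce distinct cycles. By (W1)--(W3), their total weight is at least $(W(\cF)/C)^{2j}$. If $C_0$ is large enough, then $W(\cF)/C\ge q_m^{m'+4r}$.

Take $j$ maximal with $2j(m'+4r)\le n$. Replace the last cap by three sides of a rectangle so that the length becomes $n$. This adds $O(m)$ bonds, and the bound follows. If $j=0$, then $n=O(m)$ and a single rectangle suffices.
\end{proof}

\begin{proposition}\label{prop:lower}
For $N\ge4$ and $n\ge1$,
\[
b_n\ge e^{-CN}\mu_N^n,\qquad s_{f,n}\ge e^{-CN}\mu_N^{fn} .
\]
Also $np_n\ge e^{-CN}\mu_N^n$ for even $n\ge4$, and $\limsup_n c_n(x)^{1/n}\ge\mu_N$ for $x\ne o$.
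\end{proposition}

\begin{proof}
Choose $m\le N$ with $q_m=\mu_N$, and use the cycles of Lemma~\ref{lem:tube}. At most $n$ of them lie in any translation class, which gives the bound on $p_n$. For bridges and stars we may assume that $n$ exceeds a large multiple of $m$, since otherwise a single straight walk or star suffices.

Deleting $\{o,e_2\}$ leaves a walk in the tube from $o$ to $e_2$. Extend both ends by one step in direction $-e_1$. Then extend them straight past the tube, in directions $-e_2$ and $e_2$ respectively. This gives bridges in direction $e_2$ of any prescribed length, using $O(m)$ extra bonds. If the ends are instead extended within $\{y:y_1<0\}$ to two fixed vertices that differ by $x$, we get the bound for $c_n(x)$.

For stars, fix $f$ nearest-neighbour paths from $o$ of length $O(m)$ that are otherwise disjoint. Choose them to end on first reaching $\{y:y_1=1\}$, at points whose mutual distances exceed the width of the tube by more than $2r$. Such paths are obtained by starting along the coordinate half-axes and then turning parallel to $e_1$, with the path that starts along $-e_1$ going round the others. Continue each path by a translate of one of the walks in the tube, of length $n-1$ or $n$, and truncate each arm to $n$ steps. Only $O(m)$ bonds are added or deleted. The construction is at most $e^{O(m)}$-to-one, and it changes the product of the weights by a factor $e^{O(m)}$.
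\end{proof}

\subsection{Removing links}

For the rest of this section, let $n$ be large and fix $\nu\in[\mu_{3n},\mu]$. Put $w(F)=\nu^{-|F|}W(F)$. Then $w$ has the properties (W1)--(W3), with constants that do not depend on $n$ or $\nu$. By \eqref{eq:mu},
\begin{equation}\label{eq:polybound}
\nu^{-m}p_m\le C_0m^{C_0}\qquad(3\le m\le3n).
\end{equation}

\begin{definition}
Let $j\ge\sqrt n$ be an integer. An \emph{operation of size $j$} is either
\begin{enumerate}
\item a stretch at a level $t$ for which $I_t$ contains at most $j$ vertices of the configuration, or
\item the toggling of a set of bonds that all have an endpoint on a single nearest-neighbour walk, not necessarily self-avoiding, of at most $j$ steps.
\end{enumerate}
A \emph{surgery} is a sequence of operations. Its \emph{size} is the sum of their sizes.
\end{definition}

A surgery of size $m$ adds $O(m)$ bonds. In the next lemma, all configurations and walks involved are required to lie in $[-n^2,n^2]^d$.

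\begin{lemma}\label{lem:count}
If every member of $\cA$ can be carried to a member of $\cB$ by a surgery of size at most $m$, then $w(\cA)\le e^{Cm}w(\cB)$.
\end{lemma}

\begin{proof}
There are at most $n^Ce^{Cj}\le e^{C'j}$ operations of size $j$. Summing over the compositions of the integers up to $m$ shows that there are at most $e^{Cm}$ surgeries of size at most $m$. By (W1) and Lemma~\ref{lem:stretch}, each of them is injective and changes $\log w$ by $O(m)$.
\end{proof}

\begin{lemma}\label{lem:link}
Consider a linked configuration with at most $3n$ bonds and $k\le\sqrt n$ links, one of which has length $\rho$. This link can be eliminated by a surgery of size $O(\rho+\sqrt n)$ that creates at most one cycle. The number of other links does not increase, and their total length increases by $O(k)$.
\end{lemma}

\begin{proof}
Let the link be $\{x,y\}$. Consider the first $\lceil C\sqrt n\rceil$ integers $t$ that exceed $\max\{\ell(x),\ell(y)\}+A$. Each vertex lies in $2A+1$ of the slabs $I_t$, $t\in\Z$. So, if $C$ is large, at least $\sqrt n$ of our slabs contain no link endpoint. One of these contains only $O(\sqrt n)$ vertices of the configuration. Stretch there. This does not move $x$ or $y$, and it changes the length of each other link by at most $7R$.

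Make $\{x,y\}$ active. Rotate repeatedly at one endpoint until it enters $\{\ell>t+h\}$, and then do the same at the other endpoint. Stop if the link disappears. By Lemma~\ref{lem:rotation}, this takes $O(\rho+\sqrt n)$ rotations, and the configuration remains open at $t$. If the link survives, its endpoints lie in $\Lambda_1\cup\Lambda_2$, at distance $O(\rho+\sqrt n)$ from each other. No other link endpoint is in the gap, so Lemma~\ref{lem:splice} eliminates the link.

A single nearest-neighbour walk of $O(\rho+\sqrt n)$ steps visits an endpoint of every bond toggled after the stretch. So the rotations and the splice together form one operation of that size.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $F$ be a configuration without ends that has at most $3n-C$ bonds. If two of its cycles are within distance $2r$, then a surgery of size $O(\sqrt n)$ takes $F$ to a configuration without ends and with fewer cycles.
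\end{lemma}

\begin{proof}
Choose $u,v$ on different cycles with $\|u-v\|_1$ minimal, so that $\|u-v\|_1\le2dr$. By minimality, a shortest nearest-neighbour path from $u$ to $v$ has no interior vertex in $V(F)$. Delete one bond at $u$ and one at $v$, add this path, and link the two resulting ends. There are now two fewer cycles, and the link has length $O(1)$. Apply Lemma~\ref{lem:link}.
\end{proof}

\subsection{Superposition}

\begin{lemma}\label{lem:shift}
Let $U,U'\subset\Z^d$ have at most $2n$ points each. There is a vector $v$ with $1\le|v|\le\lceil n^\theta\rceil$ such that only $O(n^{\theta-1/2})$ points of $U'+v$ are within distance $2r$ of $U$.
\end{lemma}

\begin{proof}
For fixed $u\in U$ and $u'\in U'$, at most $(4r+1)^d$ vectors $v$ satisfy $|u'+v-u|\le2r$. Averaging over $v\in\{1,\dots,\lceil n^\theta\rceil\}^d$ gives the bound $O(n^{2-d\theta})$. By \eqref{eq:theta}, $2-d\theta\le\theta-\frac12$.
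\end{proof}

\begin{proposition}\label{prop:upper}
Let $1\le k\le n^{1/8}$. Let $\cP$ be the family of configurations in $[-Rn,Rn]^d$ that have at most $n$ bonds, at most $k$ paths, and no cycles. Then
\[
w(\cP)\le e^{Ckn^\theta}.
\]
\end{proposition}

\begin{proof}
There are $n^{O(k)}$ possible sets $T$ of ends. So it suffices to fix a nonempty $T$ and to bound the weight of the family $\cP_T$ of members of $\cP$ whose set of ends is $T$.

Let $F,F'\in\cP_T$, and choose $v$ by applying Lemma~\ref{lem:shift} to $V(F)$ and $V(F')$. Let $X$ be the set of vertices of $F'+v$ within distance $2r$ of $V(F)$, so that $|X|=O(n^{\theta-1/2})$. Let $G$ consist of $F$ and of those bonds of $F'+v$ that have no endpoint in $X$. Then $G$ is a configuration without cycles, and (W1)--(W3) give
\[
w(F)w(F')\le e^{C|X|}w(G).
\]
We can recover $F$ as the union of the components of $G$ that meet $T$. We can then recover $F'$ from $v$ and the at most $2|X|$ deleted bonds. So, if $\cA$ is the family of all $G$ that arise,
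\begin{equation}\label{eq:square}
w(\cP_T)^2\le e^{Cn^\theta}w(\cA).
\end{equation}

Next we supply $G$ with links. Regard $F$ and $F'+v$ as disjoint abstract graphs, and link each $u\in T$ in the first to $u+v$ in the second. This forms a union of closed loops, each of which passes through $F$. Erase the vertices of $X$ from the second graph, and span each maximal erased run by a single link. The result is a linked configuration with bond set $G$. It has at most
\[
k'=2k+|X|=O(k+n^{\theta-1/2})
\]
links, so $k'\le\sqrt n$. Their total length is $O(kn^\theta)$.

Eliminate the links one at a time by Lemma~\ref{lem:link}. The lengths of the links at the times they are chosen add up to $O(kn^\theta+k'^2)$. We reach a configuration without ends and with at most $k'$ cycles. Now apply Lemma~\ref{lem:merge} for as long as possible, which is at most $k'$ times. The whole surgery has size
\[
O(kn^\theta+k'^2+k'\sqrt n)=O(kn^\theta)=O(n^{23/24}).
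\]
In particular there are at most $2n+o(n)$ bonds throughout, and everything stays within distance $O(n)$ of $o$. So the hypotheses of the lemmas hold at every stage.

Let $\cB$ be the family of final configurations. Each consists of $O(k+n^{\theta-1/2})$ cycles that are pairwise more than $2r$ apart, so its weight factorizes. By \eqref{eq:polybound}, the cycles in $[-n^2,n^2]^d$ with at most $3n$ bonds have total $w$-weight at most $n^C$. Hence
\[
w(\cB)\le n^{C(k+n^{\theta-1/2})}\le e^{C'kn^\theta}.
\]
Lemma~\ref{lem:count} gives $w(\cA)\le e^{Ckn^\theta}$, and \eqref{eq:square} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of the upper bound in Theorem~\ref{thm:rate}]
Proposition~\ref{prop:upper} with $\nu=\mu$ and $k=1$ gives $c_n\le e^{Cn^\theta}\mu^n$ for large $n$, and hence for all $n\ge1$ after increasing $C$. We have $b_n\le c_n$ and $c_n(x)\le c_n$, and deleting one bond of a polygon shows that $p_n\le Cc_{n-1}$. Deleting the bonds at $o$ from a star leaves at most $f$ paths. So Proposition~\ref{prop:upper}, with $fn$ in place of $n$, gives $s_{f,n}\le e^{Cn^\theta}\mu^{fn}$.

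Thus all the upper limits in Theorem~\ref{thm:main} are at most $\mu$. The matching lower bounds follow from Proposition~\ref{prop:lower}, on letting $n\to\infty$ and then $N\to\infty$.
\end{proof}

\section{Rate of convergence: proof of Theorem~\ref{thm:rate}}\label{sec:rate}

By Proposition~\ref{prop:lower}, it remains to show that $\mu_N$ converges to $\mu$ at a polynomial rate. We cut a very long walk into cubes and apply Proposition~\ref{prop:upper} in each cube. That proposition allows only a few ends, so we first explain how to join up the ends on a crowded face.

\subsection{Thinning a face}

Let $M\geq2$ be a power of two and let $Q$ be a cube of side $M$ in $\Z^{d-1}$. Put
\[
B_j=\bigl(\{1-R,\dots,0\}\times Q\bigr)+ja .
\]
These boxes are disjoint, and disjoint cubes $Q$ give disjoint families of boxes.

\begin{lemma}\label{lem:thin}
Let $F$ be a configuration without cycles that has $k\ge1$ ends in $B_0$ and no vertices in $\bigcup_{j\ge1}B_j$. By adding $O(Mk^{1-1/(d-1)}\log M)$ bonds, one can replace these $k$ ends by at most two without creating a cycle. The new vertices lie in $\bigcup_{j\ge1}B_j$, within distance $O(\log M)$ of the smallest box containing the $k$ ends.
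\end{lemma}

\begin{proof}
At each moment the ends under consideration lie in one box $B_j$. To \emph{raise} them is to extend each of them by the step $a$ into the vacant box $B_{j+1}$. We proceed in stages $i=0,\dots,\log_2M$. In stage $i$, the partition of $Q$ into dyadic cubes of side $2^i$ divides each $B_j$ into \emph{cells}. By induction, every cell holds at most $J=\max\{R,2^d\}$ ends at the start of the stage.

Do the following $J$ times. Raise the ends, and then visit in turn the cells that hold at least three of them. In such a cell some two ends belong to different paths. Choose such a pair at minimal $\ell^1$ distance, and join them by a shortest nearest-neighbour path. This path stays in the cell, and by minimality it meets no other end. No cycle is created.

After the stage, each cell holds at most two ends, which continues the induction. The number of bonds added in stage $i$ is at most
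\[
C\,2^i\min\bigl\{k,(M/2^i)^{d-1}\bigr\}\le CMk^{1-1/(d-1)} .
\]
There are $O(\log M)$ stages and $O(\log M)$ raises in all, and the lemma follows.
\end{proof}

\subsection{Cutting into cubes}

\begin{proposition}\label{prop:muN}
There is a constant $C_1$ such that, if $M$ is a large power of two and $N=C_1M^d$, then $\log(\mu/\mu_N)\le CM^{-1/(10d)}$.
\end{proposition}

\begin{proof}
Define $w$ using $\nu=\mu_N$, and put
\[
K=M^{1/10},\qquad g=K^{-1/(d-1)}\log M .
\]
Let $\omega$ be an $L$-step self-avoiding walk from $o$, with $L$ much larger than $M$. We decompose $\omega$ in $d$ rounds. Before each round we have a family of configurations without cycles, called \emph{pieces}. They have in total $O(L)$ bonds and $O(L/M)$ ends. Different pieces are treated separately and may overlap in space. Initially the only piece is $\omega$.

In round $i$, choose $z_i\in\{0,\dots,M-1\}$ so that the pieces have in total $O(L/M)$ vertices within distance $r+R$ of the hyperplanes $x_i\in z_i+M\Z$. This is possible by averaging. Delete all bonds at these vertices. Each piece splits into new pieces, one for each of the slabs that remain between the hyperplanes, and (W2) applies to this splitting. Every new end lies in the outermost $R$ levels of its slab.

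For each new piece, tile both faces of its slab by $(d-1)$-dimensional cubes of side $M$. Apply Lemma~\ref{lem:thin}, after a lattice symmetry, to each tile that has more than $K$ ends of the piece in those $R$ levels. A tile with $k>K$ ends receives $O(gMk)$ new bonds. So $O(gL)$ bonds are toggled in the round.

After round $d$ we have pieces $F_Q$ indexed by the cubes $Q$ of a grid of mesh $M$, and
\begin{equation}\label{eq:pieces}
w(\omega)\le e^{CgL}\prod_Qw(F_Q).
\end{equation}
Each $F_Q$ lies within distance $O(\log M)$ of $Q$, so it has $O(M^d)$ bonds. It also has $O(K)$ ends. Indeed, every end other than the two ends of $\omega$ was created in some round, at a tile of an ancestor of $F_Q$. That round left at most $K$ ends per tile, each within distance $O(\log M)$ of its tile. Only $O(1)$ tiles of each of the $d$ ancestors are that close to $Q$.

We now count preimages. Every vertex used in the construction is within distance $O(M)$ of $\omega$. So all of them lie in the family $\cI$ of grid cubes within distance $CM$ of a cube containing one of $\omega_0,\omega_M,\omega_{2M},\dots$. We have $|\cI|=O(L/M)$, and there are $e^{O(L/M)}$ possibilities for the grid and $\cI$.

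Given these, $\omega$ is determined by the pieces $F_Q$ and a record of the toggles. Each entry of the record specifies a bond, a round, whether the bond was added or deleted, and one of the $O(1)$ pieces that could contain it. The record is thus a subset of size $O(gL)$ of a set of size $O(LM^{d-1})$. Since $g\ge1/M$, there are $e^{O(gL\log M)}$ possible records. There are also $e^{O(gL\log M)}$ possibilities for the sizes $m_Q=|F_Q|$, $Q\in\cI$.

Fix these sizes. For each $Q$, apply Proposition~\ref{prop:upper} after a translation, with $n=m_Q+M$ and $k=O(K)$. Its hypotheses hold when $M$ is large, and $3n\le N$ when $C_1$ is large. The sum of $\prod_Qw(F_Q)$ over the possible pieces is therefore at most the exponential of
\[
CK\sum_{Q\in\cI}(m_Q+M)^\theta\le CKM^{\theta-1}\sum_{Q\in\cI}(m_Q+M)=O(LM^{-1/15}),
\]
where we used $\theta\le5/6$. Together with \eqref{eq:pieces}, this gives
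\[
\log\bigl(c_L\mu_N^{-L}\bigr)\le CL\bigl(g\log M+M^{-1/15}\bigr)\le C'LM^{-1/(10d)} .
\]
Divide by $L$, let $L\to\infty$, and use Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:rate}]
It suffices to consider large $n$. Let $M$ be a power of two within a factor $2$ of $n^{1/(d+1)}$. Propositions~\ref{prop:lower} and~\ref{prop:muN} give
\[
b_n\ge\mu^n\exp\bigl(-CM^d-CnM^{-1/(10d)}\bigr)\ge\mu^ne^{-C'n^{1-\delta}} .\qedhere
\]
\end{proof}

\section{Infinite-range step distributions: proof of Theorem~\ref{thm:smooth}}\label{sec:smooth}

Assume \eqref{eq:smooth}. Then every pair of distinct vertices is a bond. Any two nonzero vertices $x,y$ are joined by a nearest-neighbour path of length $O(|x-y|)$ that avoids $o$, so
\begin{equation}\label{eq:ratio}
D(y)\ge e^{-C|x-y|}D(x)\qquad(x,y\ne o).
\end{equation}
In this case superposition alone suffices. We also use a theorem of de Bruijn and Erd\H os \cite{BE}; see \cite[Section 1.9]{St}. It states that if $\psi\ge0$ is nondecreasing, $\sum_n\psi(n)/n^2<\infty$, and $u_{m+n}\ge u_m+u_n-\psi(m+n)$ for all $m,n\ge1$, then $u_n/n$ converges in $(-\infty,\infty]$.

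\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $\omega$ and $\omega'$ be self-avoiding walks from $o$ with $m$ and $n$ vertices, and put $N=m+n$. Translate $\omega'$ so that it starts at the last vertex of $\omega$. By Lemma~\ref{lem:shift}, whose proof does not involve $D$, a further translation by a vector of length $O(N^\theta)$ leaves only $O(N^{\theta-1/2})$ of its vertices within distance $2r$ of $\omega$. Call the set of these vertices $X$.

Move the vertices of $X$, one after another, to unused sites within distance $O(\sqrt N)$. Such sites exist because $d\ge2$ and at most $2N$ sites are ever used. Then add a bond from the last vertex of $\omega$ to the first vertex of the modified walk. The result is a self-avoiding walk $\eta$ with $N$ vertices.

By (W1) and (W2), $H(\eta)=H(\omega)+H(\omega')+O(|X|+1)$. At most $2|X|$ steps have been altered, each by $O(\sqrt N)$, and the new step has length $O(N^\theta)$. So \eqref{eq:ratio} gives
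\[
W(\eta)\ge e^{-CN^\theta}W(\omega)W(\omega').
\]
Given $m$, the pair $(\omega,\omega')$ is determined by $\eta$, the translation vector, and the indices and displacements of the moved vertices. These data have $N^{O(N^{\theta-1/2})}\le e^{CN^\theta}$ possible values. Hence $u_n=\log c_{n-1}$ satisfies
\[
u_{m+n}\ge u_m+u_n-C(m+n)^\theta .
\]
Since $\theta<1$, the sequence $u_n/n$ converges. Its limit $\log\mu$ is finite, because $c_n\le e^{Cn}$ by (W1). Finally, applying the inequality with $m=n$ along the sequence $n,2n,4n,\dots$ gives
\[
\frac{u_n}{n}\le\log\mu+C\sum_{j\ge1}(2^jn)^{\theta-1}=\log\mu+O(n^{\theta-1}),
\]
which is the stated bound.
\end{proof}

\end{document}
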